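\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb,amsmath,amsthm,hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{conjecture*}{Conjecture}
\newtheorem{thmABC}{Theorem}
\renewcommand{\thethmABC}{\Alph{thmABC}}
\newtheorem{corABC}[thmABC]{Corollary}

\newcommand{\Z}{\mathbb Z}\newcommand{\Q}{\mathbb Q}\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}\newcommand{\R}{\mathbb R}
\newcommand{\bG}{\mathbf G}\newcommand{\bH}{\mathbf H}
\newcommand{\bR}{\mathbf R}\newcommand{\bT}{\mathbf T}
\newcommand{\cO}{\mathcal O}\newcommand{\cS}{\mathcal S}
\newcommand{\fo}{\mathfrak o}\newcommand{\fg}{\mathfrak g}\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}\newcommand{\fr}{\mathfrak r}\newcommand{\fm}{\mathfrak m}
\newcommand{\fu}{\mathfrak u}\newcommand{\fv}{\mathfrak v}\newcommand{\fw}{\mathfrak w}
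\newcommand{\fsl}{\mathfrak{sl}}\newcommand{\fgl}{\mathfrak{gl}}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\GL}{GL}\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GU}{GU}\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\Irr}{Irr}\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\Mat}{Mat}
\DeclareMathOperator{\Ad}{Ad}\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\val}{val}\DeclareMathOperator{\ac}{ac}
\DeclareMathOperator{\tr}{tr}\DeclareMathOperator{\Stab}{Stab}

\begin{document}

\title[Representation growth in positive characteristic]{Representation growth of arithmetic groups in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show, for every root system, that arithmetic groups with the congruence subgroup property have the same degree of representation growth over function fields of large characteristic as over number fields. This gives the Larsen--Lubotzky conjecture in large characteristic, unconditionally outside type $A$ and assuming Serre's conjecture in type $A$. For type $A_2$ we determine the degree in every characteristic. The main tool is a substitute for the orbit method. It shows that, for large $p$ and all $\ell$ at once, the character degrees of $\bG(\fo/\pi^\ell)$ depend only on the residue field of $\fo$.
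\end{abstract}

\maketitle
\setcounter{tocdepth}{1}\tableofcontents

\section{Introduction}

For a group $\Gamma$, write $\Irr(\Gamma)$ for its finite-dimensional irreducible complex representations up to isomorphism, admitting only continuous ones if $\Gamma$ is profinite. They are counted by the \emph{representation zeta function}
\[
\zeta_\Gamma(s)=\sum_{\chi\in\Irr(\Gamma)}\chi(1)^{-s}.
\]
Its abscissa of convergence $\alpha(\Gamma)$ is the degree of polynomial growth of the number of irreducible representations of dimension at most $n$. It is unchanged on passing to a subgroup of finite index \cite[Lemma 2.2]{LM}.

For arithmetic and $p$-adic groups the subject took shape in \cite{LM,JZ,LL,Av}. Much of what is known in higher rank rests on the Kirillov orbit method, and so on an exponential map, which does not exist over $\F_q[[t]]$.

Let $F$ be a global field, $S$ a finite non-empty set of places containing the Archimedean ones, and $\cO_S$ the ring of $S$-integers. Let $\bG$ be an affine $\cO_S$-group scheme of finite type. We say that $\bG$ has \emph{type} $\Phi$ if its generic fibre is connected, simply connected and absolutely almost simple with absolute root system $\Phi$. We assume that $\bG(\cO_S)$ is infinite. It has the \emph{congruence subgroup property} (CSP) if its profinite completion maps to $\prod_{v\notin S}\bG(\cO_v)$ with finite kernel. For a function field, the Euler product of Larsen and Lubotzky \cite{LL} then shows that $\alpha(\bG(\cO_S))$ is the abscissa of convergence of
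\begin{equation}\label{eq:euler}
\prod_{v\notin S}\zeta_{\bG(\cO_v)}(s).
\end{equation}

Avni, Klopsch, Onn and Voll \cite{AKOV16} proved that over number fields, under the CSP, $\alpha(\bG(\cO_S))$ is a constant $\alpha_\Phi$ depending only on $\Phi$. One has $\alpha_{A_1}=2$ and $\alpha_{A_2}=1$ \cite{LL,AKOV13}. Over function fields, the only case of rank at least two known to us is due to Onn, Prasad and Singla \cite{OPS}. For type $A_2$ in characteristic greater than $3$ they showed that the abscissa is $1$ and that there is a double pole there. We treat all root systems.

\begin{thmABC}\label{thm:A}
For every irreducible root system $\Phi$ there is a constant $p_\Phi$ with the following property. If $F$ is a function field of characteristic greater than $p_\Phi$, $\bG$ has type $\Phi$, and $\bG(\cO_S)$ has the CSP, then $\alpha(\bG(\cO_S))=\alpha_\Phi$.
\end{thmABC}

In type $A_2$ a separate argument dispenses with the hypothesis on the characteristic.

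\begin{thmABC}\label{thm:B}
If $F$ is a function field of any characteristic, $\bG$ has type $A_2$, and $\bG(\cO_S)$ has the CSP, then $\alpha(\bG(\cO_S))=1$.
\end{thmABC}

Both theorems bear on the following conjecture, which was reduced to Serre's conjecture on the CSP in characteristic zero in \cite{AKOV16}.

\begin{conjecture*}[Larsen--Lubotzky \cite{LL}]
Let $H$ be a finite product of groups $\bG_i(F_i)$, with $\bG_i$ absolutely almost simple over the local field $F_i$, whose ranks add up to at least $2$. Then $\alpha$ takes the same value on all irreducible lattices in $H$.
\end{conjecture*}

\begin{corABC}\label{cor:C}
Suppose that the $F_i$ have characteristic $p>0$ and the $\bG_i$ have absolute root system $\Phi$.
\begin{enumerate}
\item If $p>p_\Phi$ or $\Phi=A_2$, every irreducible lattice in $H$ with the CSP has abscissa $\alpha_\Phi$.
\item If $p>p_\Phi$ and $\Phi$ is not of type $A$, the Larsen--Lubotzky conjecture holds for $H$ unconditionally.
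\end{enumerate}
\end{corABC}

Theorem~\ref{thm:A} rests on an exact local statement. Let $\fo$ be a compact discrete valuation ring with uniformiser $\pi$ and residue field $k$ of order $q$ and characteristic $p$, and put $\fo_\ell=\fo/\pi^\ell\fo$. A based root datum with an automorphism of finite order defines a quasi-split reductive group scheme over every such $\fo$. We call this an \emph{unramified group}; examples are $\GL_n$, $\SL_n$, $\GU_n$ and $\SU_n$.

\begin{thmABC}\label{thm:D}
Let $\bG$ be an unramified group, or a smooth affine group scheme over a localisation $\Z[1/M]$. There is a constant $p_0$, depending only on $\bG$, such that for $p>p_0$ and every $\ell\ge1$ the function $\zeta_{\bG(\fo_\ell)}$ depends only on $q$ and $\ell$. In particular, $\zeta_{\bG(\fo)}$ depends only on $q$.
\end{thmABC}

For large $p$, this is the uniformity conjectured in \cite[Conjecture 1.6]{AKOVsim} and, for $\GL_n$, in \cite{Onn}. It was proved for type $A_2$ and $p>3$ in \cite{OPS}. Hadas \cite{Had} proved it for smooth group schemes with a bound $p_0$ that depends on $\ell$, which gives no information on $\bG(\F_q[[t]])$. See \cite{Sin} for other known cases. Some bound on $p$ is needed, since the statement fails for $\SL_2$ when $p=2$ \cite{HS}. Together with \cite{JZ}, Theorem~\ref{thm:D} shows that for semisimple $\bG$ and $p>p_0$ the function $\zeta_{\bG(\F_q[[t]])}(s)$ is a finite sum of terms $n^{-s}f(p^{-s})$ with $f$ rational.

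The source of these results is that the numerical content of the orbit method survives without an exponential map.

\begin{thmABC}\label{thm:E}
Let $\bG$ and $p$ be as in Theorem~\ref{thm:D}. Let $G^1$ be the kernel of $\bG(\fo_\ell)\to\bG(k)$, and $\fg^1$ the corresponding kernel for the Lie algebra. For every $m$, the number of irreducible characters of $G^1$ of degree $m$ equals the number of $G^1$-orbits of size $m^2$ in the dual of $\fg^1$.
\end{thmABC}

We do not construct a linear character from a linear functional. Instead we observe that an element intertwines a linear character exactly when the character vanishes on a certain subgroup. These subgroups have bounded width, so they are definable, and the Ax--Kochen--Ershov principle compares their orders with those of their Lie counterparts. Inclusion--exclusion then matches characters with functionals.

Definability was brought to the subject by Jaikin-Zapirain \cite{JZ}, and Stasinski and Zordan \cite{SZ} combined it with monomial pairs to avoid the orbit method in characteristic zero. Our iteration of Clifford theory follows \cite{Av,AKOV16}, and the vanishing of Schur multipliers is used as in \cite{Had}.

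We do not settle the conjecture in full. The constant $p_\Phi$ is not explicit, and outside type $A_2$ our results say nothing for $p\le p_\Phi$. We also do not extend the double pole of \cite{OPS} to characteristics $2$ and $3$.

\subsection{Organisation of the paper}
Section~\ref{sec:global} derives the global results from three local propositions. Section~\ref{sec:prelim} fixes notation. In Section~\ref{sec:local} we state the orbit method in full, and deduce Theorem~\ref{thm:D} and two of the propositions. Section~\ref{sec:orbits} proves the orbit method. Section~\ref{sec:A2}, which is independent of Sections~\ref{sec:prelim}--\ref{sec:orbits}, proves the third proposition.

\section{Global results: Proofs of Theorems~\ref{thm:A} and~\ref{thm:B} and Corollary~\ref{cor:C}}\label{sec:global}

From now on $s$ is real and positive. Unless we say otherwise, implied constants may depend on $s$ and on the root system, but not on $q$. Let $r$, $N$ and $h=2N/r$ be the rank, the number of positive roots and the Coxeter number of $\Phi$, and put $\rho=(r+1)/N$.

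\subsection{Finite groups of Lie type}
Finer estimates of the following kind are in \cite{LS,AKOV16}.

\begin{lemma}\label{lem:finite}
If $\bH$ has type $\Phi$ over $\F_q$, then
\[
q^{r-Ns}\ll\zeta_{\bH(\F_q)}(s)-1\ll q^{-1}\bigl(q^{\rho-s}+q^{N(\rho-s)}\bigr).
\]
In particular $\zeta_{\bH(\F_q)}(s)\ll\max\{1,q^{r-Ns}\}$.
\end{lemma}

\begin{proof}
By convexity, any $c$ irreducible characters of a finite group $H$ satisfy
\begin{equation}\label{eq:jensen}
\textstyle\sum\chi(1)^{-s}\ge c\,(|H|/c)^{-s/2}.
\end{equation}
As $\bH(\F_q)$ has at least $q^r$ classes, this gives the lower bound.

For the upper bound it suffices to split the non-trivial characters into boundedly many sets, each having $O(q^a)$ members of degree $\gg q^b$, with $1\le b\le N$ and $a+1\le\rho b$. By \cite{LanS} the non-trivial unipotent characters form such a set, with $a=0$ and $b=h/2$. The other characters lie in Lusztig series of non-trivial semisimple classes of the dual group \cite[\S2.6]{GM}. The classes whose connected centraliser has root system $\Psi$ give a set with $a=r-\operatorname{rk}\Psi$ and $b=N-|\Psi^+|$. Then $a+1\le\rho b$, provided that every component of $\Psi$ has Coxeter number at most $hr/(r+1)$. This holds because, in types $A_r,B_r,C_r,D_r,E_6,E_7,E_8,F_4,G_2$, a proper irreducible closed subsystem has Coxeter number at most $r$, $2r-2$, $2r-2$, $2r-4$, $8$, $12$, $18$, $8$, $3$ respectively.
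\end{proof}

In a global field, $\sum_vq_v^{-x}$ converges exactly when $x>1$. Hence the product of the $\zeta_{\bG(k_v)}(s)$ over the places of good reduction has abscissa $\rho$.

\subsection{The local input}
For a reductive $\fo$-group scheme $\bG$ of type $\Phi$ put
\[
Z_\bG(s)=\zeta_{\bG(\fo)}(s)-\zeta_{\bG(k)}(s).
\]
Such a group is determined by the degree $\tau\le3$ of the splitting field of its special fibre. If $L/\Q$ is Galois and unramified at $p$, and $q=p^f$, let $\sigma$ be the conjugacy class of $\mathrm{Frob}_p^f$ in $\mathrm{Gal}(L/\Q)$. We call $(\tau,\sigma)$ the \emph{class} of $\bG$.

\begin{proposition}\label{prop:uniform}
There are $p_\Phi$, a finite Galois extension $L/\Q$, and functions $\eta_{\tau,\sigma}\colon(0,\infty)\to\R\cup\{\infty\}$ such that $Z_\bG(s)\asymp q^{\eta_{\tau,\sigma}(s)}$ whenever $p>p_\Phi$ and $\bG$ has class $(\tau,\sigma)$. The two sides are infinite together.
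\end{proposition}

\begin{proposition}\label{prop:bad}
If $\bG$ has type $\Phi$ over a local field of residue characteristic greater than $p_\Phi$, then its compact open subgroups have abscissa at most $\alpha_\Phi$.
\end{proposition}

\begin{proposition}\label{prop:A2}
Let $\fo=\F_q[[t]]$, with $q$ arbitrary, and let $\bG$ be a smooth affine $\fo$-group scheme of type $A_2$. Then $\alpha(\bG(\fo))\le1$. If $\bG$ is reductive and $s>1$, then $Z_\bG(s)\ll q^{3-4s}$.
\end{proposition}

From \cite[Theorems 1.1, 1.4, 1.5 and 2.2]{AKOV16} we use the following.
\begin{equation}\label{eq:AKOV}
\parbox{0.85\textwidth}{For every number field, every $S$ and every $\bG$ of type $\Phi$, with or without the CSP, the product \eqref{eq:euler} has abscissa $\alpha_\Phi$.}
\end{equation}

\subsection{Proof of Theorem~\ref{thm:A}}
A character counted by $Z_\bG$ lies over a non-zero co-adjoint orbit of $\bG(k)$, so it has degree $\gg q$. Thus $\eta_{\tau,\sigma}(s+\epsilon)\le\eta_{\tau,\sigma}(s)-\epsilon$. Put $\alpha_{\tau,\sigma}=\inf\{s\mid\eta_{\tau,\sigma}(s)<-1\}$. Then $\eta_{\tau,\sigma}(s)<-1$ for $s>\alpha_{\tau,\sigma}$, and $\eta_{\tau,\sigma}(s)>-1$ for $s<\alpha_{\tau,\sigma}$.

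Consider \eqref{eq:euler} over any global field, when every $v\notin S$ has good reduction and residue characteristic greater than $p_\Phi$. Its abscissa is at most the maximum of $\rho$ and of the $\alpha_{\tau,\sigma}$ for the classes that occur. It is at least $\rho$. It is at least $\alpha_{\tau,\sigma}$ if the places of class $(\tau,\sigma)$ satisfy $\sum q_v^{-1}=\infty$.

Given $(\tau,\sigma)$, take a quasi-split group over $\Q$ whose splitting field is cyclic of degree $\tau$ and linearly disjoint from $L$. By Chebotarev's theorem it has class $(\tau,\sigma)$ at a set of primes of positive density. So \eqref{eq:AKOV} gives $\alpha_{\tau,\sigma}\le\alpha_\Phi$ and $\rho\le\alpha_\Phi$. For the split group over $L$ only the class $(1,1)$ occurs, whence
\[
\alpha_\Phi=\max\{\rho,\alpha_{1,1}\}.
\]

Now let $F$ be a function field of characteristic greater than $p_\Phi$. The product over the places of good reduction has abscissa at most $\alpha_\Phi$. Take a finite Galois extension of $F$ that splits $\bG$ and contains the constant extension of degree $[L:\Q]$. Almost all places that split completely in it have class $(1,1)$, and they satisfy $\sum q_v^{-1}=\infty$. So the abscissa equals $\alpha_\Phi$. By Proposition~\ref{prop:bad}, the finitely many remaining factors do not increase it. \qed

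\subsection{Proof of Theorem~\ref{thm:B}}
Here $\rho=1$, so the abscissa is at least $1$. For $s>1$ the product over the places of good reduction converges, by Lemma~\ref{lem:finite} and Proposition~\ref{prop:A2}. At each remaining place, $\bG(\cO_v)$ is commensurable with the group of integral points of a smooth affine model, so Proposition~\ref{prop:A2} applies again. \qed

\subsection{Proof of Corollary~\ref{cor:C}}
By arithmeticity \cite{Mar,Ven}, an irreducible lattice in $H$ is commensurable, up to finite kernels, with a group $\bG(\cO_S)$ of type $\Phi$ and $S$-rank at least $2$. Theorems~\ref{thm:A} and~\ref{thm:B} give (1). Outside type $A$ the group $\bG$ is $F$-isotropic, by a theorem of Harder \cite{Har}. For isotropic groups of $S$-rank at least $2$ the CSP is known; see \cite{Rag} and the survey \cite{PR}. This gives (2). \qed

\section{Preliminaries and notation}\label{sec:prelim}

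Let $K$ be the fraction field of $\fo$. Besides local fields we consider \emph{test fields} $K=k((t))$, with $k$ any field of characteristic zero, and use the same notation for them.

\subsection{Definable sets}
We work in the Denef--Pas language. It has sorts for $K$, $k$ and $\Z$, the valuation $\val$, and an angular component map $\ac$. ``For $p$ large'' means: for all local fields whose residue characteristic exceeds a bound depending only on the finitely many formulas in use. We need four standard facts.

\begin{itemize}
\item[(T1)] (Ax--Kochen--Ershov.) A sentence that holds in all test fields holds for $p$ large.
\item[(T2)] (Pas \cite{Pas}.) In test fields, and for $p$ large, a formula in variables $x,w,m$ of the three sorts is equivalent to a finite disjoint disjunction of formulas $\theta(\ac f(x),w)\wedge\theta'(\val f(x),m)$. Here $f$ is a tuple of polynomials over $\Z$, $\theta$ is a ring formula and $\theta'$ is a Presburger formula.
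\item[(T3)] For a formula $\varphi(x,y)$ with $x\in K^j$, there is a formula $\psi(y,w,\nu)$, with residue variables $w$ and $\nu\in\Z^j$, such that for $p$ large
\[
\operatorname{vol}\{x\mid\varphi(x,y)\}=\sum_{(w,\nu)\colon\psi(y,w,\nu)}q^{-(\nu_1+\dots+\nu_j)}.
\]
This is cell decomposition \cite{Pas}, applied one variable at a time; see also \cite{CL}.
\item[(T4)] Over finite fields, a set $Y(a)$ defined by a ring formula is empty or has size $\asymp q^\delta$ for one of finitely many $\delta$, and each case is defined by a ring formula in $a$ \cite{CDM}. Given finitely many ring sentences, there is a finite Galois extension $L/\Q$ such that, for $p$ large, their truth in $\F_{p^f}$ depends only on the class of $\mathrm{Frob}_p^f$ \cite{Ax}.
\end{itemize}

\subsection{Groups of bounded complexity}
A closed subgroup of $\GL_n$ has \emph{complexity at most $D$} if its ideal is generated by polynomials of degree at most $D$ in the matrix entries. This property is preserved by intersections, conjugation and faithfully flat descent. Such a subgroup is defined by a coideal in the coalgebra of polynomials of degree at most $D$. These coideals are parametrised by a projective $\Z$-scheme $\cS_D$, and we write $\bH_a$ for the subgroup defined by a point $a$.

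By spreading out from generic points, we may invert finitely many primes and cut $\cS_D$ into finitely many strata with the following properties. On each stratum $\bH_a$ is smooth. Its number of geometric components and the root datum of its reductive quotient are constant. Its unipotent radical is $\exp\fu_a$, for a Lie algebra $\fu_a$ of nilpotent matrices depending algebraically on $a$.

\begin{lemma}\label{lem:top}
Let $p$ be large, let $A=\bH_a(k)$, and let $U=O_p(A)$ be its largest normal $p$-subgroup. Then $U=\exp\fu_a$, the group $H^2(A/U,\C^\times)$ has no $p$-torsion, and $\zeta_{A/U}(s)\asymp q^{\phi(s)}$ for a function $\phi$ depending only on the stratum.
\end{lemma}

\begin{proof}
By Lang's theorem $A/\exp\fu_a=\bR(k)$, where $\bR^\circ$ is reductive of bounded index in $\bR$. Hence $O_p(\bR(k))=1$. Let $\bR'$ be the simply connected cover of the derived group of $\bR^\circ$. The map $\bR'(k)\to\bR(k)$ has kernel and cokernel of order prime to $p$. For $p\ge5$ its source is a product of perfect groups with trivial Schur multiplier \cite[\S6.1]{GLS}. This proves the second claim.

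Put $\phi(s)=z+\sum_j\max\{0,r_j-N_js\}$, where $z$ is the dimension of the centre of $\bR^\circ$ and $j$ runs over its absolutely simple factors. Passing to a subgroup of bounded index changes $\zeta(s)$ by a bounded factor. The upper bound follows by applying Lemma~\ref{lem:finite} to $\bR'(k)$. The lower bound follows by applying \eqref{eq:jensen} to the quotient of $\bR^\circ$ by the factors with $r_j<N_js$.
\end{proof}

\subsection{Congruence quotients and flags}\label{sec:flags}
Fix $n$ and $D$; all bounds on $p$ in Sections~\ref{sec:local} and~\ref{sec:orbits} depend only on these. Let $\bG=\bH_a$, with $a\in\cS_D(K)$, have dimension $d$, and let $\ell\ge1$. Let $G$ and $\fg$ be the images in $\Mat_n(\fo_\ell)$ of $\bG(K)\cap\GL_n(\fo)$ and of $\operatorname{Lie}(\bG)\cap\Mat_n(\fo)$. Write $G^j$ for the congruence subgroups of $G$. A bar denotes reduction modulo $\pi$, and a tilde denotes the preimage in $G$ or $\fg$ of a subset of $\bar G$ or $\bar\fg$.

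For a submodule $\fm\subset\fg$ put $\fm^\vee=\Hom_\fo(\fm,K/\fo)$. Functionals extend from submodules, and $|\fm^\vee|=|\fm|$ when $k$ is finite. Every element of $\fg^\vee$ has the form $X\mapsto\tr(\Lambda X)$ with $\Lambda\in\pi^{-\ell}\Mat_n(\fo)$, so we may quantify over functionals. By Nakayama's lemma, any generating set of $\fm$ contains a generating set of at most $d$ elements.

In a test field the closure of $\bG$ over $\fo$ is smooth, by Cartier's theorem. So $G$ is the group of $k$-points of a linear algebraic $k$-group with Lie algebra $\fg$. By (T1), for $p$ large a nilpotent matrix lies in $\bar\fg$ if and only if its exponential lies in $\bar G$.

Let $\fu\subset\bar\fg$ be a Lie algebra of nilpotent matrices, and put $U=\exp\fu$, $P=\wt U$ and $\fp=\wt\fu$. A \emph{flag} for $\fu$ consists of complete flags $(\fw_i)$ of $\fu$ and $(\fv_i)$ of $\bar\fg$ on whose successive quotients $\fu$ acts trivially. By Engel's theorem, every chain of ideals of $\fu$ is part of a flag. A flag defines chains
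\[
\fp=\fp_0\supset\fp_1\supset\dots\supset0,\qquad P=P_0\supset P_1\supset\dots\supset1.
\]
The first consists of the $\wt{\fw_i}$, followed by the $\pi^j\wt{\fv_i}$ for $1\le j<\ell$. The second consists of the preimages of the $\exp\fw_i$, followed by the sets of $y\in G^j$ for which $\pi^{-j}(y-1)$ reduces into $\fv_i$.

Both chains are definable, uniformly in $a$, $\ell$ and the flag. In a test field $P_i=\exp\fp_i$. By (T1), for $p$ large the $P_i$ form a central series with factors of order $q$, and $P$ normalises every $\fp_i$.

\section{Local zeta functions and proof of Theorem~\ref{thm:D}}\label{sec:local}

\subsection{The orbit method}
The following theorem is proved in Section~\ref{sec:orbits}. Theorem~\ref{thm:E} is the case $\fu=0$ of part (1).

\begin{theorem}\label{thm:orbit}
Let $p$ be large and fix a flag. There is a surjection $\fp^\vee\to\Irr(P)$, $\lambda\mapsto\theta_\lambda$, with the following properties.
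\begin{enumerate}
\item Each $\theta$ has exactly $\theta(1)^2$ preimages, and
\[
\theta_\lambda(1)^2=|P\lambda|=[\fp:\{X\in\fp\mid\lambda([X,\fp])=0\}].
\]
\item For each $i$, the restriction of $\theta_\lambda$ to $P_i$ has an irreducible constituent $\theta_{\lambda,i}$ with this property: an element of $G$ normalising $P_i$ and $\fp_i$ fixes $\theta_{\lambda,i}$ if and only if it fixes the $P_i$-orbit of $\lambda|_{\fp_i}$.
\end{enumerate}
\end{theorem}

\subsection{Decomposition of the local zeta function}
For $\lambda\in\fg^\vee$, let $B(\fu,\lambda)$ be the product of $U$ with the image in $\bar G$ of the stabiliser of the pair $(\fp,\lambda|_\fp)$.

\begin{lemma}\label{lem:shadow}
There is a $D'$, depending only on $n$ and $D$, such that for $p$ large every $B(\fu,\lambda)$ equals $\bH_b(k)$ for some $b\in\cS_{D'}(k)$.
\end{lemma}

\begin{proof}
By (T1) it suffices to find a $D'$ that works in all test fields. There the stabiliser is an algebraic $k$-group. The product map sends its semidirect product with $P$ onto an algebraic subgroup $\mathbf B\subset\GL_n$, with unipotent kernel. Unipotent groups in characteristic zero have trivial Galois cohomology, so $B(\fu,\lambda)=\mathbf B(k)$.

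Over $\bar k((t))$ the same formula defines $\mathbf B(\bar k)$. By (T2) and quantifier elimination in $\bar k$, this set belongs to a constructible family depending only on $n$ and $D$. Hence $\mathbf B$ has bounded complexity.
\end{proof}

Given $\lambda\in\fg^\vee$, put $A_0=\bar G=B(0,0)$ and $\fu_0=0$, and define
\[
A_{j+1}=A_j\cap B(\fu_j,\lambda),\qquad U_{j+1}=O_p(A_{j+1})=\exp\fu_{j+1}.
\]
Lemmas~\ref{lem:top} and~\ref{lem:shadow} show that this makes sense. As $U_j=\exp\fu_j$ is normal in $A_{j+1}$, the $\fu_j$ increase. Let $m\le d$ be minimal with $\fu_{m+1}=\fu_m$. We call $(A_1,\dots,A_{m+1})$ the \emph{chain of $\lambda$}, and put $A_\lambda=A_{m+1}$ and $U_\lambda=U_m$.

Let $q^{2e(\lambda)}$ be the size of the $\wt{U_m}$-orbit of the restriction of $\lambda$ to $\wt{\fu_m}$. The recursion has bounded length, and $2e(\lambda)$ is the length of a definable module by Theorem~\ref{thm:orbit}(1). So $A_\lambda$ and $e(\lambda)$ are definable in terms of $a$, $\ell$ and $\lambda$.

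\begin{theorem}\label{thm:formula}
For $p$ large,
\begin{equation}\label{eq:formula}
\zeta_G(s)=q^{-d}\sum_{\lambda\in\fg^\vee}|U_\lambda|\,[\bar G:A_\lambda]^{-1-s}\,q^{-(2+s)e(\lambda)}\,\zeta_{A_\lambda/U_\lambda}(s).
\end{equation}
\end{theorem}

\begin{proof}
Consider all chains $c=(A_1\supseteq\dots\supseteq A_{m+1})$ of subgroups of $A_0=\bar G$ for which $1=U_0<\dots<U_m=U_{m+1}$, where $U_j=O_p(A_j)$ for $j\ge1$. Say that $\theta\in\Irr(\wt{U_m})$ has \emph{type} $c$ if, for each $j\le m$, its restriction to $\wt{U_j}$ has an irreducible constituent whose stabiliser in $\wt{A_j}$ is $\wt{A_{j+1}}$. That constituent is then unique, since $U_m\subset A_{j+1}$.

Apply the Clifford correspondence to $\wt{U_0}\trianglelefteq G$, then to $\wt{U_1}\trianglelefteq\wt{A_1}$, and so on until $U_j$ stops growing. Summing at each step over all characters rather than over orbit representatives, we obtain
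\[
\zeta_G(s)=\sum_c\,[\bar G:A_{m+1}]^{-1-s}\sum_{\theta\text{ of type }c}\ \sum_{\chi\in\Irr(\wt{A_{m+1}}\mid\theta)}\chi(1)^{-s}.
\]

By Theorem~\ref{thm:orbit}(2) and induction on $j$, a chain that contributes satisfies $A_{j+1}=A_j\cap B(\fu_j,\lambda_j)$ for some $\lambda_j$. So Lemma~\ref{lem:top} applies to each $A_j$. The obstruction to extending $\theta$ to $\wt{A_{m+1}}$ has $p$-power order in $H^2(A_{m+1}/U_m,\C^\times)$, and therefore vanishes. By Gallagher's theorem \cite[Corollary 6.17]{Is}, the innermost sum is $\theta(1)^{-s}\zeta_{A_{m+1}/U_m}(s)$.

Fix such a chain $c$, and choose a flag for $\fu_m$ through the ideals $\fu_j$. Let $\lambda\in\fg^\vee$. By Theorem~\ref{thm:orbit}(2), the character attached to $\lambda|_\fp$ has type $c$ if and only if $c$ is the chain of $\lambda$. By part (1), each $\theta$ arises from exactly $\theta(1)^2q^d/|U_m|$ elements $\lambda$, and for these $\theta(1)=q^{e(\lambda)}$. This gives \eqref{eq:formula}.
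\end{proof}

\subsection{Proofs of Theorem~\ref{thm:D} and Proposition~\ref{prop:bad}}
By \eqref{eq:formula}, $\zeta_G$ is determined by $d$, $\bar G$ and the numbers
\[
\#\{\lambda\in\fg^\vee\mid A_\lambda=\bH_b(k),\ e(\lambda)=e\},\qquad b\in\cS_{D'}(k),\ e\ge0.
\]
Each of these is $q^{(d-n^2)\ell}$ times the volume of a definable set of matrices $\Lambda$. By (T3) and (T2), there is a fixed tuple $f$ of polynomials such that all these data, for all $\ell$, depend only on $k$, $\ac f(a)$ and $\val f(a)$. After enlarging $f$, these values also determine the reduction $\bar a\in\cS_D(k)$, and whether $a$ lies in any prescribed constructible set.

Let $K'$ be another local field with residue field $k$. The set of values taken by $(\ac f,\val f)$ on $\cS_D(K)$ is defined by a formula with no free variable of sort $K$. By (T2) it is the same for $K'$. Thus:
\begin{equation}\label{eq:transfer}
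\parbox{0.85\textwidth}{For each $a\in\cS_D(K)$ there is an $a'\in\cS_D(K')$ with the same reduction, lying in the same prescribed constructible sets, and giving the same $\zeta_G$ for every $\ell$.}
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:D}]
If $\bG$ is smooth over $\Z[1/M]$, embed it in $\GL_n$. Then $G=\bG(\fo_\ell)$, the point $a$ is a fixed rational point, and $\ac f(a)$ and $\val f(a)$ do not depend on $K$ for $p$ large.

Now let $\bG$ be the twist of a split group $\bG_0$ by a pinned automorphism $\gamma$. Fix a closed embedding of $\bG_0\rtimes\langle\gamma\rangle$ in $\GL_n$ over $\Z$. Twisting it embeds $\bG$ in $\GL_n$ over $\fo$ with bounded complexity, so $\bG=\bH_a$ with $a\in\cS_D(\fo)$.

Choose $a'$ as in \eqref{eq:transfer} with $\bH_{a'}$ connected reductive of dimension $d$. The closure of $\bH_{a'}$ over $\fo'$ is flat. Its special fibre has dimension $d$ and lies in the smooth connected group $\bH_{\bar a}$, so it equals $\bH_{\bar a}$. The closure is therefore reductive. A reductive $\fo'$-group scheme is determined by its special fibre, so the closure is the unramified group $\bG$ over $\fo'$. Hence $\zeta_{\bG(\fo_\ell)}=\zeta_{\bG(\fo'_\ell)}$.
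\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:bad}]
Let $\bG_0$ be split of type $\Phi$, and fix a closed embedding of $\bG_0\rtimes\operatorname{Aut}(\bG_0)$ in $\GL_n$ over $\Z$. By twisting, every form of $\bG_0$ over a field is some $\bH_a$ that is geometrically conjugate to $\bG_0$. This is a constructible condition on $a$.

Apply \eqref{eq:transfer} with $K'$ of characteristic zero. We obtain a group of type $\Phi$ over $K'$ whose compact open subgroups have the same abscissa as those of $\bG$. By \cite{BH} it is a localisation of a group over a number field. Now use \eqref{eq:AKOV}.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:uniform}}
By Theorem~\ref{thm:D} we may assume that $\fo=k[[t]]$ and $\bG=\bH_a$ with $a\in\cS_D(k)$. The data attached to a functional do not change when $\ell$ is increased. So $Z_\bG(s)$ is the sum of the terms in \eqref{eq:formula} over all $\ell\ge2$ and all $\lambda$ with $\pi^{\ell-1}\lambda\ne0$.

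Sort the $\lambda$ by the first stratum of $\cS_{D'}$ that contains a $b$ with $A_\lambda=\bH_b(k)$. By Lemma~\ref{lem:top}, the term of $\lambda$ is $\asymp q^{-(2+s)e(\lambda)}$ times a power of $q$ whose exponent depends only on $s$ and the stratum. As $a$ is constant, $\ac f(a)=f(a)$ and $\val f(a)\in\{0,\infty\}$ for every polynomial $f$. So (T3) and (T2) give a finite sum
\[
Z_\bG(s)\asymp\sum_i|Y_i(a)|\,q^{\phi_i(s)}\sum_{(\ell,e,\nu)\in W_i}q^{(d-n^2)\ell-(2+s)e-\sum_j\nu_j},
\]
in which $Y_i(a)$ is defined by a ring formula and $W_i$ is a fixed Presburger set.

Each $W_i$ is a finite disjoint union of sets $m_0+\Z_{\ge0}m_1+\dots+\Z_{\ge0}m_j$ with $m_1,\dots,m_j$ linearly independent \cite{ES}. For a linear form $\mu$, the sum of $q^\mu$ over such a set converges if and only if $\mu(m_1),\dots,\mu(m_j)<0$, and it is then $\asymp q^{\mu(m_0)}$. Together with (T4), this gives finitely many ring formulas $\kappa(a)$, covering all $a$, and functions $\eta_\kappa$ such that $Z_\bG(s)\asymp q^{\eta_\kappa(s)}$ whenever $\kappa(a)$ holds.

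For each $\tau$ and $\kappa$ consider the following ring sentence: some $a$ satisfying $\kappa$ defines a geometric conjugate of $\bG_0$ with splitting degree $\tau$. Let $L$ be the field that (T4) attaches to these sentences. For each class $(\tau,\sigma)$ choose a $\kappa$ whose sentence is true in the finite fields with Frobenius class $\sigma$, and put $\eta_{\tau,\sigma}=\eta_\kappa$. Since $\tau$ determines the group over $k$, this function has the required property. \qed

\section{Co-adjoint orbits and proof of Theorem~\ref{thm:orbit}}\label{sec:orbits}

All definable families in this section have $a$, $\ell$ and the flag among their parameters.

\subsection{Matched families}
A definable family of pairs $M\subset P$, $\fm\subset\fp$ is \emph{matched} if, in every test field, $\fm$ is an $\fo$-Lie subalgebra and $M=\exp\fm$. The exponential map is not definable, but the following consequences are first-order. By (T1) they hold for $p$ large:
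\begin{itemize}
\item $M$ is a subgroup and $\fm$ is a subalgebra, and within the family $M$ determines $\fm$;
\item for each $i$, either $M\cap P_i$ and $\fm\cap\fp_i$ map onto $P_i/P_{i+1}$ and $\fp_i/\fp_{i+1}$, or they both map trivially.
\end{itemize}
In particular
\begin{equation}\label{eq:order}
|M|=|\fm|.
\end{equation}
The next lemma produces matched families. Its point is that the bounds do not depend on $\ell$.

\begin{lemma}\label{lem:width}
In a test field, let $\fm\subset\fp$ be an $\fo$-subalgebra and $M=\exp\fm$.
\begin{enumerate}
\item If $\fm$ is a sum of $\fo$-subalgebras $\fm_\nu$, then every element of $M$ is a product of $c(d)$ elements of $\bigcup_\nu\exp\fm_\nu$, where $c(d)$ depends only on $d$.
\item The group $\exp[\fm,\fm]$ is the set of products of $d$ commutators in $M$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $X_1,\dots,X_d$ generate the module $\fm$. In (1) choose them in $\bigcup_\nu\fm_\nu$.

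(1) We have $[\pi^i\fm,\pi^j\fm]\subset\pi^{i+j}\fm$. So successive approximation modulo the groups $\exp(\pi^j\fm)$ writes every element of $\exp(\pi\fm)$ as $\prod_i\exp(c_iX_i)$ with $c_i\in\pi\fo$. The quotient $M/\exp(\pi\fm)$ is a unipotent $k$-group of dimension at most $d$. Each of its lower central factors is spanned by iterated brackets of the $X_i$. A scalar multiple of such a bracket is represented by an iterated commutator of elements $\exp(cX_i)$. Thus boundedly many of these elements suffice.

(2) Let $\gamma_j$ be the lower central series of $\fm$. Its terms are $\fo$-modules, so $\gamma_{j+1}=\sum_i[X_i,\gamma_j]$. Replacing $Y_i\in\fm$ by $Y_i+Y_i'$, with $Y_i'\in\gamma_j$, multiplies $\prod_i[\exp X_i,\exp Y_i]$ by $\exp\sum_i[X_i,Y_i']$ modulo $\exp\gamma_{j+2}$. As $\fm$ is nilpotent, successive approximation shows that this product takes every value in $\exp\gamma_2$.
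\end{proof}

\subsection{Polarisations}
Let $\lambda\in\fp^\vee$, with restrictions $\lambda_i\in\fp_i^\vee$. Let $R_i$ be the stabiliser of $\lambda_i$ in $P_i$, and put
\[
\fr_i=\{X\in\fp_i\mid\lambda([X,\fp_i])=0\},\qquad\fq=\sum_i\fr_i .
\]
Let $Q$ be the set of products of $c(d)$ elements of $\bigcup_iR_i$, and put $Q_i=Q\cap P_i$ and $\fq_i=\fq\cap\fp_i$. All of these are definable.

In a test field, taking residues identifies $\fp^\vee$ with the $k$-linear dual of $\fp$. Then $R_i=\exp\fr_i$, and $\fq_i=\sum_{j\ge i}\fr_j$ is Vergne's polarisation of $\lambda_i$ \cite[\S1.3]{CG}. So $(R_i,\fr_i)$ is a matched family, and by Lemma~\ref{lem:width}(1) so is $(Q,\fq)$. Moreover
\begin{equation}\label{eq:puk}
\lambda([\fq,\fq])=0,\qquad Q_i\lambda_i=\{\nu\in\fp_i^\vee\mid\nu=\lambda\text{ on }\fq_i\}.
\end{equation}
The second identity is Pukanszky's. It holds because the orbit of the unipotent group $Q_i$ is closed and of full dimension in the affine space on the right, and $R_i$ has trivial Galois cohomology.

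By (T1), \eqref{eq:puk} holds for $p$ large, which we assume from now on. With \eqref{eq:order} it gives
\begin{equation}\label{eq:size}
[\fp:\fr_0]=|P\lambda|=[P:Q]\,|Q\lambda|=[P:Q]\,[\fp:\fq]=[P:Q]^2.
\end{equation}

\subsection{Matching linear characters with functionals}
Fix a pair $(Q,\fq)$ from this family. For $y\in G$ and an index $i$, put
\[
Q_{y,i}=Q_i\cap y^{-1}Q_iy,\qquad\fq_{y,i}=\fq_i\cap y^{-1}\fq_iy.
\]
Say that $(y,i)$ \emph{intertwines} a linear character $\chi$ of $Q$ if $\chi(yuy^{-1})=\chi(u)$ for all $u\in Q_{y,i}$. Define intertwining of $\mu\in(\fq/[\fq,\fq])^\vee$ in the same way, using $\fq_{y,i}$.

\begin{proposition}\label{prop:match}
There is a bijection $\beta_Q\colon(\fq/[\fq,\fq])^\vee\to\Hom(Q,\C^\times)$ such that $\mu$ and $\beta_Q(\mu)$ are intertwined by the same pairs $(y,i)$.
\end{proposition}

\begin{proof}
Let $T$ be a set of pairs. Let $M_T$ be the group generated by $[Q,Q]$ and the elements $yuy^{-1}u^{-1}$, with $(y,i)\in T$ and $u\in Q_{y,i}$. Put
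\[
\fm_T=[\fq,\fq]+\sum_{(y,i)\in T}(\Ad y-1)\fq_{y,i}.
\]
The number of $\chi$ intertwined by all of $T$ is $[Q:M_T]$, and the number of such $\mu$ is $[\fq:\fm_T]$. By inclusion--exclusion it suffices to show that $|M_T|=|\fm_T|$ for every $T$, as $|Q|=|\fq|$.

Suppose first that $|T|\le d+1$. Let $M_T'$ be the set of products of $d$ commutators in $Q$ and of one element $yuy^{-1}u^{-1}$ for each $(y,i)\in T$. The pairs $(M'_T,\fm_T)$ form a definable family. In a test field $Q_{y,i}=\exp\fq_{y,i}$, and $\exp$ induces an isomorphism $\fq/[\fq,\fq]\to Q/[Q,Q]$. Under it, $(\Ad y-1)X$ corresponds to $yuy^{-1}u^{-1}$, where $u=\exp X$. So Lemma~\ref{lem:width}(2) gives $M_T'=\exp\fm_T$, and the family is matched. For $p$ large, $M_T'$ is therefore a group. Hence it equals $M_T$, and $|M_T|=|\fm_T|$ by \eqref{eq:order}.

For general $T$, choose $T_0\subset T$ with $|T_0|\le d$ and $\fm_{T_0}=\fm_T$. Adding one member of $T$ to $T_0$ does not change $\fm_{T_0}$. By the first case it does not change the order of $M_{T_0}$ either. Hence $M_T=M_{T_0}$, and $|M_T|=|\fm_{T_0}|=|\fm_T|$.
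\end{proof}

\subsection{Construction of the irreducible characters}
Fix one bijection $\beta_Q$ for each $Q$. For $\lambda\in\fp^\vee$, with polarisation $(Q,\fq)$, put
\[
\chi=\beta_Q(\lambda|_\fq),\qquad\theta_{\lambda,i}=\Ind_{Q_i}^{P_i}\chi,\qquad\theta_\lambda=\theta_{\lambda,0}.
\]

Let $y\in G$ normalise $P_i$ and $\fp_i$. If $y$ fixes $\lambda_i$, then $(y,i)$ intertwines $\lambda|_\fq$, and hence $\chi$. Conversely, suppose that $(y,i)$ intertwines $\chi$. Then $\lambda_i$ and $y\lambda_i$ agree on $\fq_i\cap y\fq_iy^{-1}$. So some $\nu\in\fp_i^\vee$ agrees with $\lambda_i$ on $\fq_i$ and with $y\lambda_i$ on $y\fq_iy^{-1}$. By \eqref{eq:puk}, $\nu\in Q_i\lambda_i\cap yQ_i\lambda_i$, whence
\[
y\in Q_i\Stab(\lambda_i)Q_i .
\]

For $y\in P_i$ this means $y\in Q_i$, because $R_i\subset Q_i$. By Mackey's criterion $\theta_{\lambda,i}$ is irreducible, and by Frobenius reciprocity it occurs in the restriction of $\theta_\lambda$. For general $y$, Mackey's formula shows that $y$ fixes $\theta_{\lambda,i}$ if and only if $(y',i)$ intertwines $\chi$ for some $y'\in P_iy$. By the above, this happens if and only if $y\in P_i\Stab(\lambda_i)$. This proves part (2) of Theorem~\ref{thm:orbit}, and \eqref{eq:size} gives the formula for $\theta_\lambda(1)$. It remains to count the fibres.

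\begin{lemma}\label{lem:conj}
Consider pairs $(Q,\chi)$, with $Q\le P$ and $\chi$ linear, such that for every $i$ the character $\theta_i=\Ind_{Q_i}^{P_i}\chi$ is irreducible and $Q_i$ maps trivially to, or onto, $P_i/P_{i+1}$. If two such pairs have $\theta_i=\theta'_i$, then $(Q_i,\chi)$ and $(Q'_i,\chi')$ are $P_i$-conjugate.
\end{lemma}

\begin{proof}
We use descending induction on $i$; the hypotheses are invariant under conjugation. Both $\theta_{i+1}$ and $\theta'_{i+1}$ lie under $\theta_i$. By Clifford's theorem and induction we may therefore assume that $(Q_{i+1},\chi)=(Q'_{i+1},\chi')$. Comparing degrees gives $|Q_i|=|Q'_i|$, so we are done if $Q_i=Q_{i+1}$.

Otherwise $Q_i$ and $Q_i'$ both map onto $P_i/P_{i+1}$. They lie in the stabiliser $H$ of $(Q_{i+1},\chi)$ in $P_i$, and $H\cap P_{i+1}=Q_{i+1}$ since $\theta_{i+1}$ is irreducible. Hence $Q_i=H=Q_i'$, and on $H$ we have $\chi'=\chi\varepsilon$ for a character $\varepsilon$ of $P_i/P_{i+1}$. Then $\theta_i=\theta_i\varepsilon$. As $\theta_i$ restricts to the irreducible character $\theta_{i+1}$, Gallagher's theorem gives $\varepsilon=1$.
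\end{proof}

Let $\theta\in\Irr(P)$. By Lemma~\ref{lem:conj}, the pairs $(Q,\chi)$ constructed above that induce $\theta$ are conjugate, so there are at most $[P:Q]=\theta(1)$ of them. Each pair determines $\fq$ and $\lambda|_\fq$, so it comes from at most $[\fp:\fq]=\theta(1)$ functionals. Thus $\theta$ has at most $\theta(1)^2$ preimages. Since
\[
|\fp^\vee|=|P|=\sum_{\theta\in\Irr(P)}\theta(1)^2,
\]
equality holds for every $\theta$. This completes the proof of Theorem~\ref{thm:orbit}. \qed

\section{Groups of type $A_2$ and proof of Proposition~\ref{prop:A2}}\label{sec:A2}

Let $\bG$ be as in Proposition~\ref{prop:A2}, with Lie algebra $\fg$ over $\fo=k[[t]]$. Put $G_\ell=\bG(\fo_\ell)$, with congruence subgroups $G_\ell^j$. In this section implied constants never depend on $\ell$. They may depend on $\bG$ and $q$, but they are absolute when $\bG$ is reductive. We compare the number of conjugacy classes of $G_\ell$ with the least degree of a character that does not factor through $G_{\ell-1}$.

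\subsection{Stabilisers and degrees}

\begin{lemma}\label{lem:stab}
Let $v$ lie in $\fg$, $\fg^*$ or $\bG(\fo)$, and let $d_v$ be the differential at $1$ of its orbit map under conjugation. The stabilisers of $v \bmod t^\ell$ in $G_\ell$ and in $G_\ell^1$ have orders $\ll|\ker(d_v\bmod t^\ell)|$ and $\ll|\ker(d_v\bmod t^{\ell-1})|$ respectively.
\end{lemma}

\begin{proof}
Embed $\bG$ in some $\GL_n$. Suppose that $j$ elementary divisors of $d_v$ have valuation less than $\ell$, and that these valuations add up to $e$. The first kernel then has order $q^{(8-j)\ell+e}$.

The differential of $y\mapsto yv$ has the same elementary divisors at every $y\in\bG(\fo)$. So at each $y$ we can choose $j$ coordinates of $yv$ and $8-j$ entries of $y$ that define a map to $\fo^8$ whose Jacobian has valuation $e$. There are boundedly many choices. On the set where a given choice works, the map has bounded fibres by B\'ezout's theorem, and it sends the elements fixing $v\bmod t^\ell$ into a set of measure $q^{-j\ell}$. By change of variables these elements have measure $\ll q^{e-j\ell}$, which is the first bound.

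For the second bound, define $j$ and $e$ using $\ell-1$ in place of $\ell$. The $8-j$ entries of $y$ are now fixed modulo $t$, which saves a factor $q^{8-j}$.
\end{proof}

Let $\ell\ge2$ and $m=\lfloor\ell/2\rfloor$. The group $G_\ell^{\ell-m}$ is isomorphic to $\fg/t^m\fg$. A character of $G_\ell$ is \emph{new} if it does not factor through $G_{\ell-1}$. It then lies over some $\lambda\in\fg^*/t^m\fg^*$ with $\bar\lambda\ne0$.

\begin{lemma}\label{lem:degree}
A new irreducible character of $G_\ell$ has degree $\gg q^{2\ell}$. If $\bG$ is reductive and the form $\bar\lambda([\cdot,\cdot])$ has rank $6$, the degree is $\gg q^{3\ell}$.
\end{lemma}

\begin{proof}
Over an algebraically closed field, $\lambda([\cdot,\cdot])$ has rank at least $4$ for every non-zero $\lambda\in\fsl_3^*=\fgl_3/\text{scalars}$. Indeed, the locus of smaller rank is a closed invariant cone. If it were non-zero, it would contain the unique Borel-stable line, spanned by $E_{13}$. But there the rank is $4$.

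By compactness, the $4\times4$ minors of $d_\lambda$ are not all small when $\lambda\in\fg^*$ is primitive. By Lemma~\ref{lem:stab} the orbit of $\lambda\bmod t^m$ has size $\gg q^{4m}$. This proves the claim for fixed $\bG$.

If $\bG$ is reductive and the form has rank $j\ge4$ modulo $t$, the orbit has size $\gg q^{jm}$. For odd $\ell$, this form is also the commutator pairing on $G_\ell^m/G_\ell^{m+1}$. So the irreducible characters of $G^m_\ell$ over $\lambda$ have degree $q^{j/2}$. In both parities the degree is $\gg q^{j\ell/2}$.
\end{proof}

\subsection{Conjugacy classes}

\begin{lemma}\label{lem:classes}
The group $G_\ell$ has $O(\ell q^{2\ell})$ conjugacy classes. If $\bG$ is reductive, it has at most $q^{2\ell}(1+O(\ell/q))$.
\end{lemma}

\begin{proof}
Split $\bG$ over a finite extension $E/K$, unramified of degree at most $2$ in the reductive case. For a $3\times3$ matrix $X$, let $\delta(X)$ be the largest absolute value of a $6\times6$ minor of $\ad X\colon\fsl_3\to\fgl_3$. Put $w(X)=\min\{q^{6\ell},\delta(X)^{-1}\}$. For $Y\in\fg$ and $x\in\bG(\fo)$, the kernels of $\ad Y$ and $\Ad x-1$ on $\fg/t^\ell\fg$ have orders $\ll q^{2\ell}w(Y)$ and $\ll q^{2\ell}w(x)$.

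\smallskip
\emph{Step 1: a lower bound for $\delta$.} Put $\omega=1\wedge X\wedge X^2$. If $X$ is cyclic, the kernel of $\ad X$ on $\fgl_3$ is spanned by $1,X,X^2$, and the image is its orthogonal complement for the trace form. The non-cyclic matrices have codimension $3$. Hence $\bigwedge^6\ad X=\pm\,\omega\otimes\omega$ identically over $\Z$, where we identify $\bigwedge^6\fgl_3$ with $\bigwedge^3\fgl_3$. Restricting to $\fsl_3$ gives
\[
\delta(X)=\|\omega\|\,\|\iota\omega\|,
\]
where $\iota$ is contraction with the trace.

A non-scalar matrix has a conjugate with $X_{12}\ne0$. On that open set, conjugate in turn by a diagonal matrix and by elementary matrices in positions $(2,3)$, $(3,1)$ and $(2,1)$. This brings $X$ to the form $a+X'$ below, and $a,c,n_1,n_2,n_3$ are part of a coordinate system:
\[
X'=\begin{pmatrix}0&1&0\\n_1&c&n_2\\n_3&0&0\end{pmatrix},\qquad
W=X'^2-cX'-n_1=\begin{pmatrix}0&0&n_2\\n_2n_3&0&0\\-cn_3&n_3&-n_1\end{pmatrix}.
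\]
Now $\omega=1\wedge X'\wedge W$ has $n_1,n_2,n_3$ among its coordinates, up to sign, and vanishes exactly when they all do. Also $\iota\omega$ has the coordinate $\tr W=-n_1$. So
\begin{equation}\label{eq:delta}
\delta\ge|n_1|\max_i|n_i|.
\end{equation}

We have $\tr X=3a+c$ and $\det X=a^3+a^2c-an_1+n_2n_3$. Thus the $n_i$ have independent differentials on $\fsl_3$, and also on $\SL_3$ at the points where they all vanish. Replace each $n_i$ by a suitable component with respect to an integral basis of $E/K$. This keeps the independence, and keeps \eqref{eq:delta} up to a constant.

Summing over the valuations of the coordinates gives the following two estimates on a residue disc. The mean of $w$ is $\ll\ell q$ if $\delta\gg|f|$ for a coordinate $f$. It is $\ll\ell q^2$ if \eqref{eq:delta} holds for coordinates $n_i$.

\smallskip
\emph{Step 2: the Lie algebra.} We claim that
\begin{equation}\label{eq:lie}
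\int_\fg w(Y)\,dY\ll\ell q.
\end{equation}
The function $\delta$ is homogeneous of degree $6$ and invariant under translation by the centre of $\fg$, which has corank at least $7$. So it suffices to integrate over the compact set of $Y$ that are primitive modulo the centre. For fixed $\bG$, cover this set by finitely many small discs and use Step 1. For reductive $\bG$, use residue discs. Where $\bar Y$ is cyclic we have $\delta\ge|n_1|$, and the other discs have total measure $\ll q^{-3}$. This proves \eqref{eq:lie}.

By Lemma~\ref{lem:stab}, applied twice,
\[
\sum_{x\in G_\ell}|C_{G_\ell}(x)|\ll\#\{(x,Y)\mid\Ad(x)Y=Y\}\ll\sum_{Y\in\fg/t^\ell\fg}|\ker\ad Y|\ll\ell q^{10\ell+1}.
\]
The class number is the mean of $|C_{G_\ell}(x)|$, so this proves the first assertion for fixed $\bG$. Restricting $x$ to $G_\ell^1$ and using the second bound in Lemma~\ref{lem:stab}, we get in the same way
\begin{equation}\label{eq:scalar}
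\sum_{x\in G_\ell^1}|C_{G_\ell}(x)|\ll\ell q^{10\ell-1}.
\end{equation}

\smallskip
\emph{Step 3: the reductive case.} If $\bar x$ has distinct eigenvalues, the centraliser of $x$ is a torus, with at most $q^{2\ell}(1+O(1/q))$ points. Each of the three remaining cases contributes $O(\ell q^{2\ell-1})$ to the mean.
\begin{itemize}
\item The $x$ with $\bar x$ cyclic and having a repeated eigenvalue have measure $O(1/q)$. For them $\delta=\max\{|3|,|\tr x|,|\tr x^2|\}$. This is $1$ unless $p=3$ and $\bar x$ is unipotent. That subset has measure $O(q^{-2})$, and $\tr x$ is a coordinate on each of its discs.
\item The $x$ with $\bar x$ neither cyclic nor scalar have measure $O(q^{-3})$, and \eqref{eq:delta} applies.
\item There are at most three scalars $\bar x$. They lift to central elements, so \eqref{eq:scalar} applies. \qedhere
\end{itemize}
\end{proof}

\subsection{Proof of Proposition~\ref{prop:A2}}
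Lemmas~\ref{lem:degree} and~\ref{lem:classes} show that $\zeta_{\bG(\fo)}(s)$ converges for $s>1$.

Now let $\bG$ be reductive. Call $\lambda\in\fg^*/t^m\fg^*$ \emph{generic} if $\bar\lambda\in\fgl_3/\text{scalars}$ has distinct eigenvalues and, when $p=3$, non-zero trace. The stabiliser of a lift of such a $\lambda$ to $\fg^*$ is a maximal torus $\bT$. So there are $q^{2m}(1+O(1/q))$ generic orbits, and the characters over them have degree $\gg q^{3\ell}$.

The inertia group of a generic $\lambda$ is $I=\bT(\fo_\ell)G_\ell^m$. The quotient $I/G_\ell^{\ell-m}$ is $\bT(\fo_{\ell-m})$ for even $\ell$. For odd $\ell$ it is the semidirect product of this group with the sum of the root spaces in $\bar\fg$. By another theorem of Gallagher \cite[Problem 11.10]{Is}, $|\Irr(I\mid\lambda)|$ is the number of \emph{good} classes of this quotient. Here $x$ is good if $\lambda$ is trivial on the commutator of lifts of $x$ and $y$ for every $y$ centralising $x$.

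An element of $\bT(\fo_{\ell-m})$ whose reduction has distinct eigenvalues has centraliser $\bT(\fo_{\ell-m})$ in the quotient. It is good, because $\bT(\fo_\ell)$ is abelian. Distinct elements of this kind are not conjugate. Hence $|\Irr(I\mid\lambda)|\ge q^{2(\ell-m)}(1-O(1/q))$, and at least $q^{2\ell}(1-O(1/q))$ characters of $G_\ell$ lie over generic orbits.

By Lemma~\ref{lem:classes}, only $O(\ell q^{2\ell-1})$ characters of $G_\ell$ remain. With Lemma~\ref{lem:degree} we conclude that, for $s>1$,
\[
Z_\bG(s)\ll\sum_{\ell\ge2}\ell\bigl(q^{2\ell-3\ell s}+q^{2\ell-1-2\ell s}\bigr)\ll q^{3-4s},
\]
with a constant depending only on $s$. \qed

\end{document}
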